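\documentclass{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{conj}{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ba}{\mathbf a}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\wv}{\lfloor v\rceil}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\step}[1]{\smallskip\noindent$\rhd$ \emph{#1}}
\newcommand{\circled}[1]{\textcircled{\scriptsize #1}}
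\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\title[The Navier--Stokes limit in a confining potential]{The Navier--Stokes limit of the Boltzmann equation\\ in a confining potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the viscous hydrodynamic limit of the nonlinear Boltzmann equation for a gas held in $\R^3$ by a potential $\phi$ of order one. The result is global in time and covers DiPerna--Lions solutions, all smooth confining Morse potentials, and ill-prepared fluctuations of arbitrary size. The limit is a Navier--Stokes flow constrained to the level sets of $\phi$, together with a hydrostatic heat equation. For a class of single-well potentials, which contains all harmonic traps with frequency ratios below $3$, we prove that this three-dimensional system has a unique global weak solution for large $H^1$ data. For such potentials and well-prepared data, the hydrodynamic limit is strong and uniform on the whole time axis.
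\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The problem}

Carrapatoso, Dolbeault, H\'erau, Mischler and Mouhot \cite{CDHMM} proved the weighted Poincar\'e--Korn inequality
\begin{equation}\label{PK}
\inf_{R\in\RR_\phi}\int|u-R|^2e^{-\phi}\dd x\le C\int\big(|D^su|^2+|u\cdot\nabla\phi|^2\big)\,e^{-\phi}\dd x\,,
\end{equation}
where $D^su$ is the symmetric gradient and $\RR_\phi$ is the space of rigid fields $R(x)=\Omega\times x+z$ such that $R\cdot\nabla\phi=0$. Their purpose was to understand a trapped gas whose collisions conserve mass, momentum and energy, and the linear theory was developed in \cite{CDHMMS}. Here we study the nonlinear equation for such a gas,
\begin{equation}\label{B}
\eps\,\partial_tF+\sT F=\frac1\eps\,Q(F,F)\,,\qquad \sT:=v\cdot\nabla_x-\nabla\phi\cdot\nabla_v\,,\qquad x,v\in\R^3,
\end{equation}
when the Knudsen number $\eps$ is small. The solutions are at distance $O(\eps)$ from the equilibrium
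\[
\MM:=n\,\mu\,,\qquad n:=e^{-\phi(x)},\qquad\mu:=(2\pi)^{-3/2}e^{-|v|^2/2}.
\]
This is the regime of finite, but arbitrarily large, Reynolds number.

For $\phi=0$, Golse and Saint-Raymond \cite{GSR1,GSR2} showed that the fluctuations converge along subsequences to weak solutions of the incompressible Navier--Stokes--Fourier system. A potential of order one changes the problem in three ways. The local Knudsen number $\eps\,e^\phi$ is unbounded. Sound waves are coupled with internal gravity waves, through a system which has variable coefficients and is not elliptic. Finally, the limit itself is different. We shall prove that
\[
\frac{F-\MM}{\eps\,\MM}\rightharpoonup\rho+u\cdot v+\theta\,\frac{|v|^2-3}2\,,
\]
where
\begin{gather}
n\,(\partial_tu+u\cdot\nabla u)-\nu\,\Delta u=\nabla\pi_1+\pi_2\nabla\phi\,,\qquad\Div u=0\,,\qquad u\cdot\nabla\phi=0\,,\label{NS}\\
n\,\partial_t\rho+\Div(n\,\pi_3)=0\,,\qquad n\big(\tfrac32\,\partial_t\theta+\Div\pi_3\big)=\kappa\,\Delta\theta\,,\qquad\nabla(\rho+\theta)=\theta\,\nabla\phi\,.\label{Heat}
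\end{gather}
The $\pi_i$ are the Lagrange multipliers of the three constraints. Thus the two terms on the right of \eqref{PK} play distinct roles: $u\cdot\nabla\phi$ is forced to vanish, and $D^su$ carries the dissipation.

\subsection{Assumptions and notation}

\circled1 \emph{The potential.} We always assume that
\begin{equation}\label{H1}\tag{H1}
\phi\in C^\infty(\R^3)\text{ has only nondegenerate critical points},\quad\phi\ge c\,|x|-C\ \text{ with }c>0\,,\quad\textstyle\int n\dd x=1\,.
\end{equation}
Two more conditions are used for uniqueness only. The first concerns the bottom of the trap:
\begin{equation}\label{H2}\tag{H2}
0\text{ is the only critical point, and the extreme eigenvalues of }D^2\phi(0)\text{ satisfy }\lambda_{\max}<9\,\lambda_{\min}\,.
\end{equation}
The second concerns infinity. For some $\ell\ge2$,
\begin{equation}\label{H3}\tag{H3}
\begin{gathered}
\phi\ge c\,|x|^\ell,\quad|\nabla\phi|\ge c\,|x|^{\ell-1},\quad|D^2\phi|\le C\,|x|^{\ell-2}\quad\text{for large }|x|\,,\\
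\text{and every rigid field $R$ with }R\cdot\nabla\phi/|\nabla\phi|\in L^6(\dd x)\text{ belongs to }\RR_\phi\,.
\end{gathered}
\end{equation}
Up to an additive constant, all three conditions hold for $\phi=(1+\sum_i\lambda_ix_i^2)^{\ell/2}$ if $\ell\ge2$ and $0<\max\lambda_i<9\min\lambda_i$. They persist under smooth, compactly supported, $C^2$-small perturbations, after a translation.

\smallskip\noindent\circled2 \emph{The collisions.} Let $\mathrm d\sigma$ be the uniform probability on $\mathbb S^2$, and let
\[
Q(F,F)=\iint(F'F'_*-FF_*)\,b\dd v_*\dd\sigma\,,\qquad v',v'_*=\tfrac12\big(v+v_*\pm|v-v_*|\,\sigma\big)\,.
\]
We take $b=|v-v_*|^\alpha\,b_0\big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\big)$, with $0\le\alpha\le1$ and $b_0$ bounded above and below by positive constants. Hard spheres are included. We write $\wv=(1+|v|^2)^{1/2}$, $\mathrm d\fm=\mu\mu_*\dd v\dd v_*\dd\sigma$, and
\[
\av f=\int f\mu\dd v\,,\qquad|f|_\mu=\av{f^2}^{1/2},\qquad\aav f=\int f\,b\dd\fm\,,\qquad[f]=f'+f'_*-f-f_*\,.
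\]
The linearized operator is defined by $\av{f\LL g}=\frac14\aav{[f][g]}$. We use the following classical facts (see \cite[Sections 2 and 3]{GSR2} and \cite{BM}). The operator $\LL$ is self-adjoint and Fredholm on $L^2(\mu)$, with domain $L^2(\wv^{2\alpha}\mu)$. Its kernel is spanned by $1,v,|v|^2$. If $\Pi$ is the projection onto this kernel and $f^\perp=f-\Pi f$, then
\begin{equation}\label{gap}
|f^\perp|_\mu^2\le C\int[f]^2\min(b,1)\dd\fm\,.
\end{equation}
Let $A=v\otimes v-\frac13|v|^2\,\mathrm{Id}$, $B=\frac12(|v|^2-5)\,v$, $\hat A=\LL^{-1}A$ and $\hat B=\LL^{-1}B$. The transport coefficients are $\nu=\frac1{10}\av{\hat A:A}$ and $\kappa=\frac13\av{\hat B\cdot B}$.

\smallskip\noindent\circled3 \emph{Macroscopic states.} We denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\MM)$. A triple $U=(\rho,u,\theta)$ is identified with the function $\rho+u\cdot v+\frac12\theta\,(|v|^2-3)$, so that $\|U\|^2=\int(\rho^2+|u|^2+\frac32\theta^2)\,n\dd x$. With $p:=\rho+\theta$, we have
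\begin{equation}\label{W}
\sT U=WU+A:\nabla u+B\cdot\nabla\theta\,,\qquad WU:=\big(\Div u-u\cdot\nabla\phi\,,\ \nabla p-\theta\,\nabla\phi\,,\ \tfrac23\Div u\big)\,.
\end{equation}
The constraints in \eqref{NS}--\eqref{Heat} say that $WU=0$. The energy space is
\[
\VV:=\big\{U\in L^2(\MM):WU=0\,,\ \DD(U)<\infty\big\}\,,\qquad\DD(U):=\int\big(2\nu\,|D^su|^2+\kappa\,|\nabla\theta|^2\big)\dd x\,,
\]
with squared norm $\|U\|^2+\DD(U)$.

Let $\NN$ be the finite-dimensional space of global invariants $\psi=c_1+c_2\,(\frac12|v|^2+\phi)+R\cdot v$, $R\in\RR_\phi$, such that $e^{\delta|\psi|}\MM\in L^1$ for some $\delta>0$. Under \eqref{H3} the last condition always holds. Let $\TT_c$ be the space of smooth, compactly supported triples in $\ker W$, and set $\TT:=\TT_c+\NN$. The orthogonal projections of $L^2(\MM)$ onto $\overline\TT$ and $\NN$ are denoted by $\mathbb P$ and $\mathbb P_\NN$.

A \emph{weak solution} of \eqref{NS}--\eqref{Heat} with datum $g^0\in L^2(\MM)$ is a function $U\in L^\infty(\R_+;L^2(\MM))\cap L^2_\loc([0,\infty);\VV)$ such that, for all $\tilde U\in\TT$ and a.e. $t$,
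\begin{equation}\label{weak}
(U(t),\tilde U)=(g^0,\tilde U)+\int_0^t\!\!\int\Big((n\,u\otimes u-2\nu\,D^su):D^s\tilde u-\kappa\,\nabla\theta\cdot\nabla\tilde\theta\Big)\dd x\dd t'.
\end{equation}
Only $\mathbb Pg^0$ matters here. No energy inequality is required.

\smallskip\noindent\circled4 \emph{Kinetic solutions.} Let $G=F/\MM$, $h(z)=z\log z-z+1$, $H(F|M)=\iint h(F/M)\,M\dd x\dd v$, and
\[
J:=\frac n{\eps^2}\,(G'G'_*-GG_*)\,,\qquad\fd:=\frac{n^2}{\eps^4}\,(G'G'_*-GG_*)\log\frac{G'G'_*}{GG_*}\,.
\]
A \emph{renormalized solution} of \eqref{B} with datum $F^0$ is a nonnegative $F\in C([0,\infty);L^1)$, with $F(0)=F^0$, that has two properties. First,
\begin{equation}\label{ren}
(\eps\,\partial_t+\sT)\,\beta(G)=\eps\,\beta'(G)\iint J\,b\,\mu_*\dd v_*\dd\sigma\qquad\text{for all }\beta\in C^1_c([0,\infty))\,.
\end{equation}
Second, the entropy inequality holds relative to the stationary Maxwellians near $\MM$: for all $t\ge0$ and all $\psi$ in a fixed neighbourhood of $0$ in $\NN$,
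\begin{equation}\label{ent}
H(F(t)|\MM e^\psi)+\frac{\eps^2}4\int_0^t\!\!\int\aav\fd\dd x\dd t'\le H(F^0|\MM e^\psi)\,.
\end{equation}
These are the properties delivered by the DiPerna--Lions construction \cite{DL1,DL2,Li}. Indeed, the approximate solutions conserve each $\psi\in\NN$, and \eqref{ent} follows by lower semicontinuity. Our results apply to all such solutions, however they are obtained. Local conservation laws are not assumed.

\subsection{Main results}

\begin{theo}[Hydrodynamic limit]\label{T1}
Assume \eqref{H1}. Let $F_\eps$ be renormalized solutions of \eqref{B} with $H(F^0_\eps|\MM)\le C_0\,\eps^2$, where $C_0$ is arbitrary. Every sequence $\eps\to0$ has a subsequence along which
\[
\frac{F^0_\eps-\MM}\eps\rightharpoonup g^0\MM\quad\text{in }L^1(\R^6)\,,\qquad\frac{F_\eps-\MM}\eps\rightharpoonup U\MM\quad\text{in }L^1((0,T)\times\R^6)\text{ for all }T>0\,.
\]
Here $g^0\in L^2(\MM)$, and $U$ is a weak solution of \eqref{NS}--\eqref{Heat} with datum $g^0$. Moreover, for a.e. $t$,
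\begin{equation}\label{EI}
\tfrac12\,\|U(t)\|^2+\int_0^t\DD(U)\dd t'\le\liminf_{\eps\to0}\,\eps^{-2}H(F_\eps^0|\MM)\,.
\end{equation}
\end{theo}

The flow \eqref{NS} depends on three space variables, and its layers are coupled by viscosity. Nevertheless it is globally well posed for large data. We denote by $\nabla_{\!\tau}$ the gradient along the level sets of $\phi$.

\begin{theo}[Global well-posedness of the limit]\label{T2}
Assume \eqref{H1}--\eqref{H3}. For every $U^0\in\VV$, there is exactly one weak solution $U$ with datum $U^0$. It belongs to $C([0,\infty);L^2(\MM))$. There are $a\in(1,2)$ and $\lambda>0$, depending only on $\phi,\nu,\kappa$, such that for all $t,T>0$
\begin{gather}
\operatorname*{ess\,sup}_{(0,T)}\int n^{5/4}\min(|x|,1)^{2-a}\,|\nabla_{\!\tau}u|^2\dd x<\infty\,,\label{reg}\\
\tfrac12\,\|U(t)\|^2+\int_0^t\DD(U)\dd t'=\tfrac12\,\|U^0\|^2,\qquad\|U(t)-\mathbb P_\NN U^0\|\le e^{-\lambda t}\,\|U^0-\mathbb P_\NN U^0\|\,.\label{EE}
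\end{gather}
\end{theo}

\begin{theo}[Full and uniform convergence]\label{T3}
Assume \eqref{H1}--\eqref{H3}. In Theorem \ref{T1}, suppose that $(F_\eps^0-\MM)/\eps\rightharpoonup g^0\MM$ as $\eps\to0$ and that $U^0:=\mathbb Pg^0\in\VV$. Then the whole family converges to the solution $U$ of Theorem \ref{T2}. If in addition $\eps^{-2}H(F^0_\eps|\MM)\to\frac12\|U^0\|^2$, then
\begin{equation}\label{unif}
\lim_{\eps\to0}\ \sup_{t\ge0}\ \Big\|\frac{F_\eps(t)-\MM}\eps-U(t)\,\MM\Big\|_{L^1(\R^6)}=0\,.
\end{equation}
\end{theo}

For example, \eqref{unif} holds for $F^0_\eps=\MM\,e^{\eps U^0}$ with any $U^0\in\TT$. Together with \eqref{EE}, it describes the entire evolution of the gas, including its exponential return to equilibrium, up to an error $o(\eps)$.

\subsection{Main tools}

\circled1 \emph{A Korn-type inequality in space-time.} On macroscopic states, $\eps\,\partial_t+v\cdot\nabla_x$ is an overdetermined elliptic operator, as $D^s$ is on vector fields. This gives compactness in $x$.

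\smallskip\noindent\circled2 \emph{Pointwise cancellations for the waves.} We never study the spectrum of $W$. Local identities for the entropy $\frac32\theta-\rho$, the wave energy and the potential vorticity $q=\curl u\cdot\nabla\phi$ show that the waves do not act on the mean flow, whatever the topology of the level sets.

\smallskip\noindent\circled3 \emph{Weights that depend on $\phi$.} Multiplication by a function of $\phi$ preserves both constraints in \eqref{NS} and commutes with $u\cdot\nabla$. Weighted estimates on $u$ and $q$ therefore contain neither pressure nor cubic terms. An improved Hardy inequality makes them subcritical at the bottom of the trap.

\subsection{Earlier work and a conjecture}

The derivation of Leray solutions from DiPerna--Lions solutions was initiated in \cite{BGL}, advanced in \cite{LM2}, and achieved in \cite{GSR1,GSR2,LeM}. External and self-consistent forces are considered in \cite{EML,ASR,BDV}, among others. In these works the force vanishes with $\eps$ in the units of \eqref{B}, and the reference equilibrium is uniform. We know of no earlier Navier--Stokes limit of the Boltzmann equation around $e^{-\phi}\mu$ with a confining $\phi$ of order one.

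Section \ref{S2} follows the strategy of \cite{GSR2}. The square-root fluctuation, the relaxation estimate, the symmetrization of the conservation defects and the splitting of the fluxes come from that paper, and the dispersion argument comes from \cite{GSR0}. Since the equation is different, we give complete proofs, which need no $\eps$-dependent truncation in $v$.

For $\phi=x_3$, system \eqref{NS} is Majda's layered model \cite[Chapter 6]{Maj}. Basari\'c, Bella, Feireisl, Oschmann and Titi \cite{BBFOT} derived it from the compressible Navier--Stokes--Fourier system, in a slab and for well-prepared data, and constructed global strong solutions by means of the vertical vorticity. This is the closest result at the fluid level; see also \cite{Sc}, and \cite{DG} for a geometric viewpoint. Barotropic fluids have a different, anelastic, limit \cite{Mas}.

The local treatment of fast waves goes back to \cite{LM1} and was used for variable rotation in \cite{GaSR}. The role of the potential vorticity in averaging is classical for constant coefficients \cite{EM}. Our use of the commutator lemma of \cite{DL3} to gain parabolic regularity is in the spirit of \cite{BCC}.

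We do not prove uniqueness for several wells, or for data that are merely in $L^2$. The number $9$ in \eqref{H2} comes from Lemma \ref{hardy}, and we have no reason to think that it is a true threshold.

\begin{conj}
Theorem \ref{T2} holds without the condition $\lambda_{\max}<9\,\lambda_{\min}$.
\end{conj}

\subsection{Outline}

Section \ref{S2} contains the kinetic estimates. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{S3}, \ref{S4} and \ref{S5} respectively.

\section{Kinetic toolboxes and approximate conservation laws}\label{S2}

We work under the hypotheses of Theorem \ref{T1} and often omit the index $\eps$. The spaces $L^p_\loc$ refer to compact subsets of $[0,\infty)\times\R^3_x$, on which $n$ is bounded from below. Fix a smooth $\gamma:\R\to[0,1]$, equal to $1$ on $(-\infty,\frac32]$ and to $0$ on $[2,\infty)$. Let $\beta(z)=(z-1)\,\gamma(z)$, and set
\[
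g=\frac2\eps\big(\sqrt G-1\big),\quad\hat g=\frac{\beta(G)}\eps\,,\quad U_\eps=\Pi\hat g\,,\quad I=\mathbf 1_{G>3/2}\,,\quad k=\frac{2n}{\eps^2}\Big(\sqrt{G'G'_*}-\sqrt{GG_*}\Big).
\]
We have $|\hat g|\le C|g|$, $k^2\le\fd$ and $h(z)\ge(\sqrt z-1)^2$. Hence \eqref{ent} with $\psi=0$ gives
\begin{equation}\label{basic}
\sup_t\|g\|^2\le4\,C_0\,,\qquad\int_0^\infty\!\!\int\aav{k^2}\le\int_0^\infty\!\!\int\aav\fd\le4\,C_0\,.
\end{equation}
Direct computation gives
\begin{equation}\label{alg}
\frac{[g]}\eps=\frac kn-\frac12\,(g'g'_*-gg_*)\,,\qquad J=k\sqrt{GG_*}+\frac{\eps^2k^2}{4n}\,.
\end{equation}
We shall also use
\begin{equation}\label{Jv}
\wv^2\,|J|\le C\,e^{|v|^2/32}\,|k|\sqrt{GG_*}+C\,\eps^2\,\fd/n\,.
\end{equation}
Indeed, if $G'G'_*\ge e^{\wv^2/32}GG_*$, the last term dominates $\wv^2|J|$. Otherwise we use $|J|=\frac12|k|\,(\sqrt{G'G'_*}+\sqrt{GG_*})\le e^{\wv^2/64}|k|\sqrt{GG_*}$.

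\subsection{Global invariants and velocity moments}

\begin{lem}\label{inv}
If $e^{\delta|\psi|}\MM\in L^1$ for some $\delta>0$, in particular if $\psi\in\TT$, then
\begin{equation}\label{close}
\sup_{t\ge0}\iint\Big|\frac{G-1}\eps-\hat g\Big|\,|\psi|\,\MM\dd x\dd v\le C_\psi\sqrt\eps\,.
\end{equation}
If $\psi\in\NN$, then $\sup_{t\ge0}|(U_\eps(t)-U_\eps(0),\psi)|\to0$.
\end{lem}

\begin{proof}
The integrand in \eqref{close} is at most $\eps^{-1}GI\,|\psi|\,\MM$. Where $\log G\ge1+\delta|\psi|/8$, we have $G|\psi|\le C\,h(G)$, and the contribution is $O(\eps)$. Elsewhere $G|\psi|\le Ce^{\delta|\psi|/4}$. Since $\iint I\MM\le C\eps^2$, H\"older's inequality bounds this second contribution by $C\eps^{-1}\eps^{3/2}$.

The difference $H(F|\MM e^\psi)-H(F|\MM)$ equals $-\iint F\psi$ plus a constant independent of $F$. For small $\psi\in\NN$, inequality \eqref{ent} for $\pm\psi$ thus gives $|\iint(F(t)-F^0)\,\psi|\le C_0\eps^2$. We conclude by \eqref{close}.
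\end{proof}

\begin{prop}[Moment toolbox]\label{mom}
Let $w=\min(g^2,\eps^{-2})$. The following functions are bounded in $L^1_\loc$:
\[
\eps^{-1}|g^\perp|_\mu\,,\qquad\big|\wv^{-2}w\big|_\mu\,,\qquad\av{e^{|v|^2/8}\,w}\,,\qquad\av{\wv^2g^2}\,.
\]
\end{prop}

\begin{proof}
By \eqref{gap} and \eqref{alg}, $\eps^{-1}|g^\perp|_\mu\le C\,(n^{-1}\aav{k^2}^{1/2}+|g|_\mu^2)$. This gives the first bound. The second follows from $w\le|g|\,|\Pi g|+\eps^{-1}|g^\perp|$ and $|\Pi g|\le C\wv^2|g|_\mu$. It implies the third, because $\wv^2e^{|v|^2/8}\in L^2(\mu)$.

Where $\log G\ge1+\wv^2/4$, we have $\wv^2g^2\le16\,h(G)/\eps^2$. Elsewhere $\eps|g|\le Ce^{|v|^2/8}$, so that $g^2\le|g|\,|\Pi g|+Ce^{|v|^2/8}\eps^{-1}|g^\perp|$. The last bound follows by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Compactness}

\begin{prop}[Compactness toolbox]\label{comp}
The family $|g|_\mu^2$ is locally equi-integrable in $(t,x)$. Moreover,
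\begin{equation}\label{small}
|g-U_\eps|_\mu^2+|\hat g-U_\eps|_\mu^2+\av{\wv\,g^2I}+\eps^{-2}\av{e^{|v|^2/12}\,I}\longrightarrow0\quad\text{in }L^1_\loc\,,
\end{equation}
and, for every compact $K\subset[0,\infty)\times\R^3$,
\begin{equation}\label{transl}
\lim_{\delta\to0}\,\limsup_{\eps\to0}\,\sup_{|y|\le\delta}\,\|U_\eps(t,x+y)-U_\eps(t,x)\|_{L^2(K)}=0\,.
\end{equation}
\end{prop}

\begin{proof}
\step{Equi-integrability.} By Proposition \ref{mom} and the entropy bound, the regions $|v|>L$ and $G>L$ contribute $O(L^{-2})$ and $O(1/\log L)$ to $\int_K|g|^2_\mu$. On the remaining region $g^2\le4f$, where
\[
f:=\eps^{-2}(G-1)^2\,\gamma(G/L)\le C_L\,w\,.
\]
By \eqref{ren}, \eqref{alg} and $\sqrt{G_*}\le1+\eps|g_*|$,
\[
\av{|(\eps\,\partial_t+\sT)f|}\le C_L\,\aav{|k|\,(|g|+|g_*|)+\eps\,k^2/n}\,,
\]
which is bounded in $L^1_\loc$.

Let $E\subset K$ be measurable, with time slices $E_t$, and let $(X_s,V_s)$ be the measure-preserving flow of $\sT$. We compare $f(t,x,v)$ with $f(t+\eps s,X_s,V_s)$ and change variables. For small $s>0$ this gives
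\[
\int_E\int_{|v|\le L}f\le Cs+\iiint_{|v|\le L+1}f(t,x,v)\,\mathbf 1_E\big(t-\eps s,X_{-s}(x,v)\big)\dd v\dd x\dd t\,.
\]
Locally uniformly, $\partial_vX_{-s}=-s\,(\mathrm{Id}+O(s^2))$. For given $(t,x)$, the velocities that contribute to the last integral therefore fill a set of measure at most $2s^{-3}|E_{t-\eps s}|$.

At times when $|E_{t-\eps s}|\le|E|^{1/2}$, we use the Cauchy--Schwarz inequality in $v$ and the second bound of Proposition \ref{mom}. The other times have measure at most $|E|^{1/2}$, and there we use \eqref{basic}. Altogether,
\[
\int_E\int_{|v|\le L}f\le C_{K,L}\,\big(s+s^{-3/2}|E|^{1/4}+|E|^{1/2}\big)\,.
\]
We choose $L$ large, then $s$ small, then $|E|$ small.

\step{Proof of \eqref{small}.} The function $|g^\perp|_\mu\le|g|_\mu$ tends to $0$ locally in measure, hence in $L^2_\loc$. Let $r=\min(1,\eps|g|)$. Then
\[
\av{g^2r}\le2\,|g^\perp|_\mu^2+C\,|g|_\mu^2\min(1,\eps|g|_\mu)\to0\quad\text{in }L^1_\loc\,.
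\]
We have $|\hat g-g|\le C|g|\,r$, $I\le Cr$, and $\eps^{-2}I\le C\min(w,g^2r)$. This proves \eqref{small} without the weights in $v$. The weights are recovered by interpolation with the last two bounds of Proposition \ref{mom}.

\step{Proof of \eqref{transl}.} Fix $0\le\chi\in C_c^\infty(\R^3_v)$, $\chi\ne0$, and let $P$ run over the monomials in $v$ of degree at most $3$. Consider the constant-coefficient operator
\[
\mathfrak A\,U:=\big(\av{\chi\,P\,(\partial_s+v\cdot\nabla_x)\,U}\big)_P\qquad\text{on }\R_s\times\R^3_x\,.
\]
Its symbol is injective at each $(\tau,\xi)\neq0$. Indeed, if it annihilates $U$, then the cubic polynomial $(\tau+v\cdot\xi)\,U(v)$ is orthogonal to itself in $L^2(\chi\mu)$, so that $U=0$. We cut off a smooth homogeneous left inverse of the symbol near the origin. This produces kernels $K_0,K_1\in L^1(\R^4)$ such that
\[
U=K_0*U+K_1*\mathfrak AU\,,
\]
and convolution with $\nabla_{s,x}K_1$ is bounded on $L^2$.

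Take $s=t/\eps$ and $\vartheta\in C_c^\infty((0,\infty)\times\R^3)$. We integrate \eqref{ren} against $\chi P\mu$, and integrate the force term by parts in $v$. By \eqref{Jv}, Proposition \ref{mom} and \eqref{small},
\[
\mathfrak A(\vartheta U_\eps)=S_\eps+\Div_{s,x}r_\eps\,,
\]
where $S_\eps$ is bounded in $L^1(\mathrm dt\dd x)$ and $r_\eps\to0$ in $L^2(\mathrm dt\dd x)$. Operator norms on $L^p$ are unchanged by the dilation of time. Hence, up to a term which tends to $0$ in $L^2$, the $L^1$ modulus of continuity of $\vartheta U_\eps$ in $x$ is controlled by those of $K_0$ and $K_1$. This is \eqref{transl} in $L^1$, away from $t=0$. The equi-integrability of $|U_\eps|^2_\mu\le C|g|_\mu^2$ gives the full statement.
\end{proof}

\subsection{Conservation defects and fluxes}

\begin{prop}\label{flux}
For $\xi\in\ker\LL$ and $\zeta\in\{A,B\}$, we have in $L^1_\loc$
\[
\frac1\eps\,\aav{\xi\,\beta'(G)\,J}\to0\,,\qquad\frac1\eps\,\av{\zeta\,\hat g}-\frac12\,\av{\zeta\,U_\eps^2}-\frac1{4n}\,\aav{[\hat\zeta]\,k}\to0\,.
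\]
\end{prop}

\begin{proof}
Let $\Gamma=\beta'(G_*)\,\beta'(G')\,\beta'(G'_*)$. The integral $\aav{\xi\,\beta'(G)\,\Gamma J}$ converges absolutely by \eqref{Jv}, and it vanishes by the collision symmetries. Distinguishing the cases $I_*=1$ and $I_*=0$, we see that
\[
|\beta'(G)\,(1-\Gamma)|\,\sqrt{GG_*}\le C\,\big(\eps\,|g_*|\,I_*+I'+I'_*\big)\,.
\]
By \eqref{Jv}, the defect is thus bounded by
\[
C\,\aav{k^2}^{1/2}\,\aav{e^{|v|^2/16}\big(g_*^2I_*+\eps^{-2}I'+\eps^{-2}I'_*\big)}^{1/2}+C\,\eps\,\aav\fd/n\,.
\]
For the primed terms we use $|v|^2\le|v'|^2+|v'_*|^2$ and exchange pre- and post-collisional velocities. Since $b\le C\wv\lfloor v_*\rceil$, the bound tends to $0$ by \eqref{basic} and \eqref{small}.

For the fluxes, we write
\[
\eps^{-1}\hat g=\eps^{-1}g+\eps^{-1}(\gamma(G)-1)\,g+\tfrac14\,\gamma(G)\,g^2.
\]
The second term contributes at most $\av{g^2I}+\eps^{-2}\av{|\zeta|^2I}$, which tends to $0$. The difference $\gamma(G)g^2-U_\eps^2$ tends to $0$ in $L^1_\loc(L^1(\mu))$. It is also bounded with the extra weight $e^{|v|^2/8}$, because $\gamma(G)g^2\le Cw$. So the third term contributes $\frac14\av{\zeta U_\eps^2}+o(1)$. Finally, by \eqref{alg},
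\[
\frac1\eps\,\av{\zeta g}=\frac1{4n}\,\aav{[\hat\zeta]\,k}-\frac18\,\aav{[\hat\zeta]\,(g'g'_*-gg_*)}\,.
\]
Since $b\,[\hat\zeta]\in L^2(\fm)$, we may replace $g$ by $U=U_\eps$ in the last term, by \eqref{small}. As $[U]=0$, we have $U'U'_*-UU_*=-\frac12[U^2]$. The last term thus equals $\frac14\av{\zeta U_\eps^2}+o(1)$.
\end{proof}

Recall that $\frac12\av{AU^2}=u\otimes u-\frac13|u|^2\,\mathrm{Id}$ and $\frac12\av{BU^2}=\frac52\,\theta u$. We take the moments of \eqref{ren} and use \eqref{W} and the skew-symmetry of $\sT$ in $L^2(\MM)$. This gives
\begin{equation}\label{wave}
\eps\,\partial_tU_\eps+WU_\eps=\eps\,(S^0_\eps+\Div S^1_\eps)\,,\qquad S^0_\eps,\,S^1_\eps\text{ bounded in }L^1_\loc\,.
\end{equation}
More precisely, for $\tilde U\in\TT_c$ and up to a term which tends to $0$ in $L^1_\loc(\mathrm dt)$,
\begin{equation}\label{slow}
\frac{\mathrm d}{\mathrm dt}(U_\eps,\tilde U)=\int\Big(n\,u_\eps\otimes u_\eps+\tfrac14\aav{[\hat A]\,k}\Big):\nabla\tilde u\dd x+\int\Big(\tfrac52\,n\,\theta_\eps u_\eps+\tfrac14\aav{[\hat B]\,k}\Big)\cdot\nabla\tilde\theta\dd x\,.
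\end{equation}

\section{Acoustic and gravity waves: proof of Theorem \ref{T1}}\label{S3}

\subsection{Constraints and dissipation}

Along a subsequence, $\hat g(0)\rightharpoonup g^0$ in $L^2(\MM)$, $\hat g\rightharpoonup U$ weakly-$*$ in $L^\infty(\R_+;L^2(\MM))$, and $k\rightharpoonup\bar k$ in $L^2(b\dd\fm\dd x\dd t)$. By \eqref{small}, $U=\Pi U$ is also the limit of $U_\eps$. The convergences stated in Theorem \ref{T1} follow from \eqref{close} with $\psi=1$.

We have $|\beta'(G)\sqrt{GG_*}-1|\le C\eps\,(|g|+|g_*|)$. By \eqref{alg} and Proposition \ref{mom}, we can pass to the limit in \eqref{ren} and obtain $\sT U=\iint\bar k\,b\,\mu_*\dd v_*\dd\sigma$. In particular, the polynomial $\sT U$ has coefficients in $L^2(\mathrm dt\dd x)$. Since $\bar k$ inherits the symmetries of $k$,
\[
\av{\psi\,\sT U}=-\tfrac14\,\aav{[\psi]\,\bar k}\qquad\text{for all $\psi$ in the domain of }\LL\,.
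\]
Taking $\psi\in\ker\LL$ gives $WU=0$. Taking $\psi=\hat A$ and $\psi=\hat B$ and using the $O(3)$ invariance of $\LL$ gives
\begin{equation}\label{visc}
\tfrac14\,\aav{[\hat A]\,\bar k}=-2\nu\,D^su\,,\qquad\tfrac14\,\aav{[\hat B]\,\bar k}=-\kappa\,\nabla\theta\,.
\end{equation}
For $\psi=\hat A:D^su+\hat B\cdot\nabla\theta$, we have $\av{\psi\,\sT U}=\frac14\aav{[\psi]^2}=2\nu|D^su|^2+\kappa|\nabla\theta|^2$. By the Cauchy--Schwarz inequality, this quantity is at most $\frac14\aav{\bar k^2}$. Hence
\begin{equation}\label{lsc}
\int_0^t\DD(U)\dd t'\le\liminf_{\eps\to0}\frac14\int_0^t\!\!\int\aav\fd\dd x\dd t'.
\end{equation}
By Korn's inequality on balls, $\nabla u\in L^2_\loc$.

\subsection{The waves do not act on the mean flow}

\begin{lem}\label{division}
If $\tilde U\in\TT_c$, there are smooth, compactly supported $\ba$ and $c$ such that $\tilde u=\ba\times\nabla\phi$ and $\nabla\tilde\theta=c\,\nabla\phi$.
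\end{lem}

\begin{proof}
We know that $\tilde u\cdot\nabla\phi=0$ and $\nabla\tilde\theta\times\nabla\phi=\curl\nabla\tilde p=0$. By a partition of unity the claim is local, and it is clear where $\nabla\phi\ne0$. Near a critical point, we use $y=\nabla\phi(x)$ as coordinates. Every smooth $\R^3$-valued function $X(y)$ satisfies
\[
X(y)=\nabla_y\int_0^1X(sy)\cdot y\dd s+\Big(\int_0^1s\,(\curl_yX)(sy)\dd s\Big)\times y\,,
\]
and the first term vanishes if $X\cdot y\equiv0$. If instead $X\times y\equiv0$, then $X_1=0$ on $\{y_1=0\}$. So $X_1=c\,y_1$ with $c$ smooth, and then $X=c\,y$.
\end{proof}

Let $\tilde u=\ba\times\nabla\phi$ be as above, let $u$ be any $H^1_\loc$ field, and set $\omega=\curl u$ and $q=\omega\cdot\nabla\phi$. From $u\cdot\nabla u=\omega\times u+\frac12\nabla|u|^2$ and $\Div(n\tilde u)=0$, we get
\begin{equation}\label{lamb}
\int n\,u\otimes u:\nabla\tilde u=-\int\Div(nu)\,u\cdot\tilde u-\int n\,(\omega\cdot\ba)\,(u\cdot\nabla\phi)+\int n\,q\,u\cdot\ba\,.
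\end{equation}

\begin{prop}\label{cc}
For $\tilde U\in\TT_c$, in the sense of distributions in $t>0$,
\[
\int n\,u_\eps\otimes u_\eps:\nabla\tilde u\dd x\to\int n\,u\otimes u:\nabla\tilde u\dd x\,,\qquad\int n\,\theta_\eps u_\eps\cdot\nabla\tilde\theta\dd x\to0\,.
\]
\end{prop}

\begin{proof}
A superscript $\delta$ denotes mollification in $x$ at scale $\delta$. In this proof, integrals are taken against $\vartheta(t)\dd x\dd t$, with $\vartheta\in C_c^\infty(0,\infty)$. We write $X\simeq Y$ if $\lim_{\delta\to0}\limsup_{\eps\to0}|X-Y|=0$.

By \eqref{transl}, both $U^\delta_\eps-U_\eps$ and $\delta\,\nabla U_\eps^\delta$ tend to $0$ in $L^2_\loc$ in this iterated limit. We may therefore replace $U_\eps$ by $U^\delta_\eps$. Until the end of the proof, $(\rho,u,\theta)$ stands for $U_\eps^\delta$, and $\bar u$, $\bar q$ refer to the weak limit. With $s=\frac32\theta-\rho$, equation \eqref{wave} gives
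\begin{equation}\label{sys}
\eps\,\partial_t\rho+n^{-1}\Div(nu)=r_1\,,\qquad\eps\,\partial_tu+\nabla p-\theta\,\nabla\phi=r_2\,,\qquad\eps\,\partial_ts+u\cdot\nabla\phi=r_3\,.
\end{equation}
Each $r_i$ is the sum of two terms. The first is a commutator of the mollifier with $\nabla\phi$, and is $O(\delta)$ in $L^2_\loc$. The second is locally $O_\delta(\eps)$ in $L^1_tC^1_x$. For fixed $\delta$, the function $U_\eps^\delta$ is locally bounded in $L_t^\infty C^1_x$. Two rules follow, for integrals with smooth compactly supported coefficients. The product of an $r_i$ with $U^\delta_\eps$ or with $\nabla U^\delta_\eps$ is $\simeq0$. So is $\eps\,\partial_t$ of any quadratic expression in $U_\eps^\delta$ and $\nabla U_\eps^\delta$.

\step{The heat flux.} We have $\frac52\theta=s+p$. By Lemma \ref{division} and \eqref{sys},
\[
\int n\,s\,u\cdot\nabla\tilde\theta=\int n\,c\,s\,u\cdot\nabla\phi\simeq-\frac12\int n\,c\,\eps\,\partial_t(s^2)\simeq0\,.
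\]
The local energy identity of \eqref{sys} gives
\[
\int n\,p\,u\cdot\nabla\tilde\theta=-\int\tilde\theta\,\Div(n\,p\,u)\simeq\frac12\int n\,\tilde\theta\,\eps\,\partial_t\big(\rho^2+|u|^2+\tfrac32\theta^2\big)\simeq0\,.
\]

\step{The momentum flux.} We treat the three terms of \eqref{lamb} in turn. Since $\tilde u\cdot\nabla\phi=0$,
\[
-\int\Div(nu)\,u\cdot\tilde u\simeq\int n\,(\eps\,\partial_t\rho)\,u\cdot\tilde u\simeq-\int n\,\rho\,\tilde u\cdot\eps\,\partial_tu\simeq\int n\,\rho\,\tilde u\cdot\nabla p\,.
\]
Next, $\eps\,\partial_t\omega=\nabla\theta\times\nabla\phi+\curl r_2$, and the term $\curl r_2$ is negligible after an integration by parts. Thus
\[
-\int n\,(\omega\cdot\ba)(u\cdot\nabla\phi)\simeq\int n\,(\omega\cdot\ba)\,\eps\,\partial_ts\simeq-\int n\,s\,\ba\cdot(\nabla\theta\times\nabla\phi)=\int n\,s\,\tilde u\cdot\nabla\theta\,.
\]
These two contributions cancel, because $\Div(n\tilde u)=0$ and
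\[
\rho\,\nabla p+s\,\nabla\theta=\nabla\big(\tfrac12\,\rho^2+\tfrac34\,\theta^2\big)\,.
\]

In the third term, $q=\Div(u^\delta_\eps\times\nabla\phi)$ differs from $q^\sharp:=\Div\big((u_\eps\times\nabla\phi)^\delta\big)$ by the divergence of an $O(\delta)$ commutator. We may therefore replace $q$ by $q^\sharp$. Now $\Div\big((\nabla p_\eps-\theta_\eps\nabla\phi)\times\nabla\phi\big)=0$. By \eqref{wave}, $\partial_tq^\sharp$ is then locally bounded in $L^1_tC^1_x$, uniformly in $\eps$. So $q^\sharp\to\bar q^\delta$ strongly in $L^2_\loc$ as $\eps\to0$, and
\[
\int n\,q\,u\cdot\ba\simeq\int n\,\bar q^\delta\,\bar u^\delta\cdot\ba\simeq\int n\,\bar q\,\bar u\cdot\ba=\int n\,\bar u\otimes\bar u:\nabla\tilde u\,.
\]
The last equality is \eqref{lamb} for $\bar u$, which satisfies both constraints.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $\tilde U\in\TT_c$. The right-hand side of \eqref{slow} is locally equi-integrable in $t$. Hence $(U_\eps(t),\tilde U)$ converges locally uniformly on $[0,\infty)$, and \eqref{weak} follows from \eqref{visc} and Proposition \ref{cc}. For $\tilde U\in\NN$, identity \eqref{weak} is given by Lemma \ref{inv}.

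To prove \eqref{EI}, we insert in \eqref{ent} the convexity inequality
\[
h(G)\ge\eps\psi\,(G-1)-(e^{\eps\psi}-1-\eps\psi)\,,
\]
where $\psi(x,v)$ is bounded. We average over a short time interval and pass to the limit with the help of \eqref{lsc}. At Lebesgue points of $U$, this gives \eqref{EI} with $(U(t),\psi)-\frac12\|\psi\|^2$ in place of $\frac12\|U(t)\|^2$. It remains to take the supremum over $\psi$.\qed

\section{The limit system: proof of Theorem \ref{T2}}\label{S4}

We assume \eqref{H1}--\eqref{H3}. By the Morse lemma and the gradient flow, some diffeomorphism of $\R^3\setminus\{0\}$ maps the level sets of $\phi$ onto the centred spheres. On each level set, $|x|$ and $|\nabla\phi|$ vary by at most a fixed factor. The unit normal $e=\nabla\phi/|\nabla\phi|$ satisfies $|\nabla e|\le C/|x|$.

Let $N=(2\phi-2\phi(0))^{1/2}$. The cutoffs
\[
\chi_j=\gamma(\phi/j)\,\big(1-\gamma(jN^2)\big)
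\]
are functions of $\phi$, are compactly supported in $\R^3\setminus\{0\}$, and satisfy $|\nabla\chi_j|\le C/|x|$. By Hardy's inequality, $\nabla(\chi_jf)\to\nabla f$ in $L^2(\mathrm dx)$ whenever $f\in L^6$ and $\nabla f\in L^2$.

The spaces $\VV$ and $\TT$, as well as \eqref{weak}, split into a velocity part and a thermal part $(\rho,\theta)$. We call $V$ the velocity part of $\VV$.

\subsection{The energy space}

\begin{lem}\label{dense}
Every $u\in V$ has the form $u=R+z$, with $R\in\RR_\phi$ and $\|z\|_{L^6}+\|\nabla z\|_{L^2}\le C\|D^su\|_{L^2}$ for the Lebesgue measure. The space $\TT$ is dense in $\VV$. There is $\lambda>0$ such that
\begin{equation}\label{coer}
\lambda\,\|U-\mathbb P_\NN U\|^2\le\DD(U)\qquad\text{for all }U\in\VV\,.
\end{equation}
\end{lem}

\begin{proof}
Korn's inequality holds on balls with a constant independent of the radius. Together with Sobolev's inequality, it gives the decomposition with some rigid field $R$. Since $R\cdot e=-z\cdot e\in L^6$, we have $R\in\RR_\phi$ by \eqref{H3}. The velocity part of \eqref{coer} follows; it is also a consequence of \eqref{PK}.

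We have $\chi_jz\to z$ in $V$. The Piola transform by the diffeomorphism above turns $\chi_jz$ into an $H^1$ field $Z(y)$, compactly supported away from $0$, with $\Div Z=0$ and $y\cdot Z=0$. Convolution with a radial mollifier $\eta$ preserves both properties. Indeed, $y\,\eta=\nabla\eta_1$ with $\eta_1\in C_c^\infty$, so that
\[
y\cdot(\eta*Z)=\eta*(y\cdot Z)+\eta_1*\Div Z\,.
\]
Transforming back proves density for the velocity part.

For the thermal part, $\nabla p=\theta\nabla\phi$ implies $p=P(\phi)$ and $\theta=P'(\phi)$, because the level sets are connected. After subtracting a multiple of $\frac12|v|^2+\phi\in\NN$, we have $\|\theta\|_{L^6}\le C\|\nabla\theta\|_{L^2}$. The measure $n\dd x$ satisfies a Poincar\'e inequality, since $\frac12|\nabla\phi|^2-\Delta\phi\to\infty$ (see \cite[Appendix A.1]{CDHMM}). Hence
\[
\inf_{c\in\R}\int|p-c|^2\,n\le C\int\theta^2\,|\nabla\phi|^2\,n\le C\,\|\theta\|_{L^6}^2\,.
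\]
This proves \eqref{coer}. Cutting off by $\chi_j$ and mollifying in the variable $\phi$, we approximate $\theta$ in $\dot H^1$ by functions $P_j'(\phi)$ with $P_j'\in C_c^\infty(\phi(0),\infty)$. We choose $P_j=0$ near infinity, which gives elements of $\TT_c$. The last inequality, applied to the differences, shows that $P_j(\phi)\to p$ in $L^2(n)$ modulo constants.
\end{proof}

\begin{lem}[Improved Hardy inequality]\label{hardy}
As $r\to0$, uniformly for $w\in V$ supported in $B_r$,
\[
\int\frac{|\nabla N|^2}{N^2}\,|w|^2\dd x\le\Big(\frac{4\,\lambda_{\max}}{9\,\lambda_{\min}}+o(1)\Big)\int|\nabla w|^2\dd x\,.
\]
\end{lem}

\begin{proof}
Let $y=\Psi(x)$ be Morse coordinates, so that $|y|=N$ and $D\Psi(0)^TD\Psi(0)=D^2\phi(0)$. The Piola transform $Z(y)=D\Psi\,w/\det D\Psi$ is divergence-free and tangent to the spheres. For radial $\eta$ we get $0=\int Z\cdot\nabla(y_i\eta)=\int Z_i\,\eta$. So $Z$ has zero mean on almost every sphere, and so does $\tilde Z=\det D\Psi(0)\,D\Psi(0)^{-1}Z$. The radial Hardy inequality and the spectral gap of $\mathbb S^2$ give
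\[
\int|\nabla_y\tilde Z|^2\dd y\ge\Big(\frac14+2\Big)\int\frac{|\tilde Z|^2}{|y|^2}\dd y\,.
\]
Now $\tilde Z\circ\Psi$ is the product of $w$ by a smooth matrix equal to $\mathrm{Id}$ at $0$. Therefore $|\tilde Z|=(1+o(1))|w|$ and
\[
|\nabla_y\tilde Z|\le\big(\lambda_{\min}^{-1/2}+o(1)\big)\,|\nabla w|+o(1)\,|w|/N\,.
\]
The Jacobian is constant up to a factor $1+o(1)$, and $|\nabla N|^2\le\lambda_{\max}+o(1)$. The result follows.
\end{proof}

\begin{lem}\label{surf}
For $u\in V$ and any weight $\varpi\ge0$ which is a function of $\phi$,
\[
\int\varpi\,|\nabla_{\!\tau}u|^2\dd x\le C\int\varpi\,\Big(\frac{q^2}{|\nabla\phi|^2}+\frac{|u|^2}{|x|^2}\Big)\dd x\,.
\]
\end{lem}

\begin{proof}
On almost every level set $\Sigma$, the field $u$ is tangent and of class $H^1$. It satisfies $\curl_\Sigma u=q/|\nabla\phi|$ and $\Div_\Sigma u=u\cdot(e\cdot\nabla e)$. By Bochner's formula, the squared $L^2(\Sigma)$ norm of its covariant derivative is
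\[
\int_\Sigma\big((\Div_\Sigma u)^2+(\curl_\Sigma u)^2-K_\Sigma\,|u|^2\big)\,,
\]
where the Gauss curvature satisfies $|K_\Sigma|\le|\nabla e|^2$. The normal component of $\nabla_{\!\tau}u$ is bounded by $|\nabla e|\,|u|$. We conclude by the coarea formula.
\end{proof}

\subsection{The potential vorticity}

From now on, $U$ is \emph{any} weak solution with datum $U^0\in\VV$, and we work on a bounded interval $(0,T)$.

\begin{prop}\label{PV}
We have $q\in L^\infty_tL^2_{x,\loc}\cap L^2_tH^1_{x,\loc}$. For every smooth compactly supported $\zeta=\zeta(\phi)$ and a.e. $t$,
\begin{equation}\label{Q}
\int\zeta^2n\,q(t)^2\le\int\zeta^2n\,(q^0)^2+C\int_0^t\!\!\int\big(\zeta^2\,|D^2\phi|^2+|\nabla\zeta|^2\,|\nabla\phi|^2\big)\,|\omega|^2,
\end{equation}
where $C$ depends only on $\nu$.
\end{prop}

\begin{proof}
For $\psi\in C_c^\infty(\R^3)$, the field $\tilde u=\nabla\psi\times\nabla\phi$ is admissible in \eqref{weak}. We have $\int n\,u\cdot\tilde u=\int n\,q\,\psi$ and $2\int D^su:D^s\tilde u=\int\omega\cdot\curl\tilde u$. Moreover,
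\[
\curl\tilde u=-\Delta\psi\,\nabla\phi+M\nabla\psi+\nabla(\nabla\psi\cdot\nabla\phi)\,,\qquad M:=\Delta\phi\,\mathrm{Id}-2\,D^2\phi\,.
\]
Using \eqref{lamb} with $\ba=\nabla\psi$, we find that $m=nq\in L^2_\loc$ solves
\[
\partial_tm+\Div(u\,m)=\nu\,\Div(\nabla q+M\omega)\,,\qquad m(0)=n\,q^0.
\]
We mollify in $x$:
\begin{equation}\label{moll}
\partial_tm^\delta+u\cdot\nabla m^\delta-r_\delta=\nu\,\Div\big(\nabla q^\delta+(M\omega)^\delta\big)=\nu\,\Div\big(n^{-1}\nabla m^\delta+f_\delta\big)\,.
\end{equation}
Since $m$ and $\nabla u$ are in $L^2_\loc$, the commutator $r_\delta$ tends to $0$ in $L^1_\loc$, by \cite[Lemma II.1]{DL3}. By Friedrichs' lemma, $f_\delta$ is bounded in $L^2_\loc$.

Let $T_j$ be the truncation at height $j$, and let $B_j(z)=\int_0^zT_j\le z^2/2$. We multiply \eqref{moll} by $\zeta^2T_j(m^\delta)$. The transport term disappears, because $\Div(\zeta^2u)=0$. We are left with
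\[
\frac{\mathrm d}{\mathrm dt}\int\zeta^2B_j+\nu\int\frac{\zeta^2}n\,|\nabla T_j|^2=\nu\int B_j\Div\frac{\nabla\zeta^2}n-\nu\int f_\delta\cdot\big(\zeta^2\,\nabla T_j+T_j\nabla\zeta^2\big)+\int\zeta^2\,T_j\,r_\delta\,,
\]
where $B_j$ and $T_j$ are evaluated at $m^\delta$. We absorb $\nabla T_j$ by Young's inequality and integrate in time. The right-hand side is then at most $C+Cj\int_0^T\!\int\zeta^2|r_\delta|$, with $C$ independent of $j$ and $\delta$. Letting $\delta\to0$ and then $j\to\infty$ proves the regularity of $q$.

We now multiply \eqref{moll} by $\zeta^2n^{-1}T_j(m^\delta)$ and take the same two limits. This gives
\[
\frac12\int\zeta^2n\,q(t)^2=\frac12\int\zeta^2n\,(q^0)^2-\nu\int_0^t\!\!\int(\nabla q+M\omega)\cdot\nabla(\zeta^2q)\,.
\]
Inequality \eqref{Q} follows from Young's inequality and $|q|\le|\nabla\phi|\,|\omega|$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

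Existence follows from Leray's Galerkin argument in $\TT$, or from Theorem \ref{T1}. We prove the other statements for an arbitrary weak solution.

\step{A localized energy identity.} Let $\zeta=\zeta(\phi)$ be smooth, with compact support $K\not\ni0$. By Proposition \ref{PV} and Lemma \ref{surf}, $\nabla_{\!\tau}u\in L^\infty_tL^2(K)$. Since $u\cdot\nabla u=u\cdot\nabla_{\!\tau}u$,
\[
\Big|\int n\,(u\cdot\nabla u)\cdot\zeta\tilde u\Big|\le C\,\|u\|_{L^3(K)}\,\|\tilde u\|_{L^6(K)}\,.
\]
If $\tilde u\in\TT$, then $\zeta\tilde u\in\TT_c$. So \eqref{weak} and Lemma \ref{dense} give $\partial_t(\zeta u)\in L^2_tV'$, and we may test this derivative against $\zeta u\in L^2_tV$. The cubic term vanishes, because $\Div(n\zeta^2u)=0$. Since $u$ and $\zeta^2u$ are divergence-free, $2\int D^su:D^s(\zeta^2u)=\int\nabla u:\nabla(\zeta^2u)$. Hence, for a.e. $t$,
\begin{equation}\label{LE}
\frac12\,\|\zeta u(t)\|^2+\nu\int_0^t\!\!\int\big(|\nabla(\zeta u)|^2-|\nabla\zeta|^2\,|u|^2\big)\dd x\dd t'=\frac12\,\|\zeta u^0\|^2.
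\end{equation}
Replacing $\zeta$ by $\chi_j\zeta$ and using Hardy's inequality, we remove the restriction $0\notin K$.

\step{Proof of \eqref{reg}.} By \eqref{H2}, we can fix $a\in(1,2)$ with $a^2\lambda_{\max}<9\,\lambda_{\min}$. Take $\zeta_j=(N^2+1/j)^{-a/4}\,\gamma(N^2/r^2)$, with $r$ small. On its support,
\[
|\nabla\zeta_j|\le\frac a2\,\frac{|\nabla N|}N\,\zeta_j+C_r\,.
\]
Lemma \ref{hardy}, applied to $\zeta_ju$, gives $c>0$ and $C$ independent of $j$ such that
\[
\int|\nabla\zeta_j|^2|u|^2\le(1-c)\int|\nabla(\zeta_ju)|^2+C\,\|u\|^2.
\]
The norms $\|\zeta_ju^0\|$ are bounded, by Hardy's inequality and $a<2$. Thus \eqref{LE} bounds $\zeta_ju$ in $L^\infty_tL^2_x$, and both $\nabla(\zeta_ju)$ and $|\nabla\zeta_j|\,|u|$ in $L^2_{t,x}$. By Fatou's lemma,
\begin{equation}\label{sub}
\operatorname*{ess\,sup}_{(0,T)}\int_{B_1}|x|^{-a}\,|u|^2+\int_0^T\!\!\int_{B_1}|x|^{-a}\,|\nabla u|^2<\infty\,.
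\end{equation}

Next, let $\zeta$ be a positive function of $\phi$, smooth for $x\ne0$, equal to $N^{-a/2}$ near $0$ and to $\phi^{-2}$ near infinity. We approximate it as above near $0$, and by $\gamma(\phi/j)\,\zeta$ near infinity. Uniformly in $j$, the coefficient of $|\omega|^2$ in \eqref{Q} is $O(|x|^{-a})$ near $0$ and $O(|x|^{-2\ell-4})$ near infinity. By Lemma \ref{dense}, $\omega$ is the sum of an $L^2$ function of $t$ alone and of an element of $L^2_{t,x}$. So \eqref{Q} and \eqref{sub} show that $\int\zeta^2n\,q^2$ is bounded on $(0,T)$.

The weight $\varpi=n^{5/4}\min(N,1)^{2-a}$ satisfies $\varpi\le Cn\,\zeta^2|\nabla\phi|^2$ and $\varpi/|x|^2\le Cn\,(1+|x|^{-a})$. Lemma \ref{surf} and \eqref{sub} now give \eqref{reg}.

\step{Proof of \eqref{EE}.} Set $\|w\|_X^4=\int n^2\varpi^{-1}|w|^4\dd x$. The weight $n^2\varpi^{-1}=n^{3/4}\min(N,1)^{a-2}$ has finite moments of all orders. It belongs to $L^3(\mathrm dx)$ precisely because $a>1$. By Lemma \ref{dense} and Rellich's theorem, the embedding $V\subset X$ is compact. Consequently, for every $\eta>0$,
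\begin{equation}\label{ehr}
\|w\|_X^2\le\eta\int|D^sw|^2\dd x+C_\eta\,\|w\|^2.
\end{equation}
By \eqref{reg} and the tangency of $w_1$, for $w_1,w_2\in V$ and a.e. $t\in(0,T)$,
\begin{equation}\label{tri}
\int n\,|w_1\cdot\nabla u|\,|w_2|\dd x\le C_T\,\|w_1\|_X\,\|w_2\|_X\,.
\end{equation}
Integrations by parts in these convergent integrals are justified with the cutoffs $\chi_j$, since $w_1\cdot\nabla\chi_j=0$. Thus the convection term in \eqref{weak} equals $-\int n\,(u\cdot\nabla u)\cdot\tilde u$, and this expression vanishes for $\tilde u=u$.

By density, $\partial_tU\in L^2_t\VV'$. This gives the continuity of $U$ and the energy equality. Since $\mathbb P_\NN U$ is conserved, the exponential decay follows from \eqref{coer}.

\step{Uniqueness.} Let $U_1$ and $U_2$ be two weak solutions with the same datum. Both satisfy \eqref{tri}. Testing the difference of the two equations against $U_1-U_2$, we obtain, with $w=u_1-u_2$,
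\[
\frac12\,\frac{\mathrm d}{\mathrm dt}\|U_1-U_2\|^2+\DD(U_1-U_2)=-\int n\,(w\cdot\nabla u_1)\cdot w\le C_T\,\|w\|_X^2\,.
\]
We conclude by \eqref{ehr} and Gr\"onwall's lemma.\qed

\section{Convergence on the whole time axis: proof of Theorem \ref{T3}}\label{S5}

The first statement follows from Theorems \ref{T1} and \ref{T2}. It matters here that uniqueness requires no energy inequality, because the right-hand side of \eqref{EI} also contains the energy of the waves.

To prove \eqref{unif}, it suffices to consider sequences $\eps\to0$ and $t_\eps\to t\in[0,\infty]$, and we are free to extract subsequences. Set $U(\infty)=\mathbb P_\NN U^0$. By \eqref{EE}, $U$ is continuous on $[0,\infty]$ and the energy equality holds up to $t=\infty$. We apply \eqref{lsc} on $(0,t')$ and let $t'\uparrow t$. Together with \eqref{ent}, this gives
\[
\limsup_{\eps\to0}\,\eps^{-2}H(F_\eps(t_\eps)|\MM)\le\tfrac12\,\|U^0\|^2-\int_0^t\DD(U)=\tfrac12\,\|U(t)\|^2.
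\]
If $t<\infty$, let $\psi$ be any element of $\TT$. If $t=\infty$, let $\psi=U(\infty)\in\NN$. In both cases,
\[
\eps^{-1}\iint(F_\eps(t_\eps)-\MM)\,\psi\to(U(t),\psi)\,,
\]
by Lemma \ref{inv} and the locally uniform convergence obtained in Section \ref{S3}. We use the identity
\[
H(F|\MM e^{\eps\psi})=H(F|\MM)-\eps\iint(F-\MM)\,\psi+\iint(e^{\eps\psi}-1-\eps\psi)\,\MM
\]
to deduce that
\[
\limsup_{\eps\to0}\,\eps^{-2}H(F_\eps(t_\eps)|\MM e^{\eps\psi})\le\tfrac12\,\|U(t)-\psi\|^2.
\]
The Csisz\'ar--Kullback inequality reads $\|F-M\|_{L^1}^2\le2\,(\|F\|_{L^1}+\|M\|_{L^1})\,H(F|M)$. Moreover, $\eps^{-1}(e^{\eps\psi}-1)\to\psi$ in $L^1(\MM)$. Hence
\[
\limsup_{\eps\to0}\Big\|\frac{F_\eps(t_\eps)-\MM}\eps-U(t_\eps)\,\MM\Big\|_{L^1}\le C\,\|U(t)-\psi\|\,,
\]
with an absolute constant $C$. The right-hand side vanishes if $t=\infty$. If $t<\infty$, it can be made arbitrarily small by Lemma \ref{dense}.\qed

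\begin{thebibliography}{99}\small

\bibitem{ASR} D.~Ars\'enio and L.~Saint-Raymond, \emph{From the Vlasov--Maxwell--Boltzmann system to incompressible viscous electro-magneto-hydrodynamics}, Vol.~1, EMS, 2019.

\bibitem{BM} C.~Baranger and C.~Mouhot, Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials, \emph{Rev. Mat. Iberoam.} 21 (2005).

\bibitem{BGL} C.~Bardos, F.~Golse and C.~D.~Levermore, Fluid dynamic limits of kinetic equations II, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{BBFOT} D.~Basari\'c, P.~Bella, E.~Feireisl, F.~Oschmann and E.~S.~Titi, On the incompressible limit of a strongly stratified heat conducting fluid, arXiv:2212.10902.

\bibitem{BCC} P.~Bonicatto, G.~Ciampa and G.~Crippa, Weak and parabolic solutions of advection--diffusion equations with rough velocity fields, \emph{J. Evol. Equ.} 24 (2024).

\bibitem{BDV} M.~Briant, A.~Debussche and J.~Vovelle, The Boltzmann equation with an external force on the torus: incompressible Navier--Stokes--Fourier hydrodynamical limit, arXiv:1906.02960.

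\bibitem{CDHMM} K.~Carrapatoso, J.~Dolbeault, F.~H\'erau, S.~Mischler and C.~Mouhot, Weighted Korn and Poincar\'e--Korn inequalities in the Euclidean space and associated operators, \emph{Arch. Ration. Mech. Anal.} 243 (2022).

\bibitem{CDHMMS} K.~Carrapatoso, J.~Dolbeault, F.~H\'erau, S.~Mischler, C.~Mouhot and C.~Schmeiser, Special macroscopic modes and hypocoercivity, \emph{J. Eur. Math. Soc.}

\bibitem{DL1} R.~J.~DiPerna and P.-L.~Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989).

\bibitem{DL3} R.~J.~DiPerna and P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).

\bibitem{DL2} R.~J.~DiPerna and P.-L.~Lions, Global solutions of Boltzmann's equation and the entropy inequality, \emph{Arch. Rational Mech. Anal.} 114 (1991).

\bibitem{DG} T.~D.~Drivas and D.~Glukhovskiy, Geometry of strong forces in continuum mechanics, arXiv:2607.27165.

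\bibitem{EM} P.~F.~Embid and A.~J.~Majda, Averaging over fast gravity waves for geophysical flows with arbitrary potential vorticity, \emph{Comm. Partial Differential Equations} 21 (1996).

\bibitem{EML} R.~Esposito, R.~Marra and J.~L.~Lebowitz, Solutions to the Boltzmann equation in the Boussinesq regime, \emph{J. Stat. Phys.} 90 (1998).

\bibitem{GaSR} I.~Gallagher and L.~Saint-Raymond, Weak convergence results for inhomogeneous rotating fluid equations, \emph{J. Anal. Math.} 99 (2006).

\bibitem{GSR0} F.~Golse and L.~Saint-Raymond, Velocity averaging in $L^1$ for the transport equation, \emph{C. R. Math. Acad. Sci. Paris} 334 (2002).

\bibitem{GSR1} F.~Golse and L.~Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels, \emph{Invent. Math.} 155 (2004).

\bibitem{GSR2} F.~Golse and L.~Saint-Raymond, The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials, \emph{J. Math. Pures Appl.} 91 (2009).

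\bibitem{LeM} C.~D.~Levermore and N.~Masmoudi, From the Boltzmann equation to an incompressible Navier--Stokes--Fourier system, \emph{Arch. Ration. Mech. Anal.} 196 (2010).

\bibitem{Li} P.-L.~Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications III, \emph{J. Math. Kyoto Univ.} 34 (1994).

\bibitem{LM1} P.-L.~Lions and N.~Masmoudi, Une approche locale de la limite incompressible, \emph{C. R. Acad. Sci. Paris} 329 (1999).

\bibitem{LM2} P.-L.~Lions and N.~Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics I, II, \emph{Arch. Ration. Mech. Anal.} 158 (2001).

\bibitem{Maj} A.~J.~Majda, \emph{Introduction to PDEs and waves for the atmosphere and ocean}, Courant Lecture Notes 9, AMS, 2003.

\bibitem{Mas} N.~Masmoudi, Rigorous derivation of the anelastic approximation, \emph{J. Math. Pures Appl.} 88 (2007).

\bibitem{Sc} S.~Scrobogna, Global existence and convergence for non-dimensionalized incompressible Navier--Stokes equations in low Froude number regime, arXiv:1702.07564.

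\end{thebibliography}
\end{document}
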